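\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\G{{\mathcal G}}
\def\W{{\mathcal W}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\len}{len}

\title{Artin groups of finite type that are not CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Artin groups of finite type satisfy several weak forms of nonpositive curvature, and they have been expected to act properly and cocompactly on CAT(0) spaces. We show that the groups of types $D_n$ ($n\ge4$), $E_6$, $E_7$, $E_8$, $F_4$ and $H_4$ have no such action. This settles the question for every irreducible type except braid groups on at least eight strands and their finite index subgroups of type $B$. The method also shows that a finite extension of a CAT(0) group need not be CAT(0).
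\end{abstract}

\section{Introduction and review}

A group is \emph{CAT(0)} if it acts geometrically (properly, cocompactly and by isometries) on a CAT(0) space. Many consequences of this property survive when the curvature condition is weakened. When a group is only known to satisfy a weak condition, one would like to know whether the weakness lies in the construction or in the group.

Let $\A$ be an Artin group of finite type and $\G=\A/\<\Delta^2\>$. Bestvina \cite{B} constructed a cocompact $\G$--complex with a non-symmetric distance whose balls are convex, as a substitute for a CAT(0) space. His theorem has since been strengthened. Huang and Osajda \cite{HO} proved that $\A$ is a Helly group, and Haettel \cite{H} gave such complexes metrics with convex geodesic bicombings. The step that remained was CAT(0) itself. It was taken by Brady \cite{Br} for at most three generators, by Brady and McCammond \cite{BM} for types $A_4$ and $B_4$, and by Haettel--Kielak--Schwer \cite{HKS} and Jeong \cite{J} for braids on six and seven strands.

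In the other direction, Brady and McCammond \cite[Theorem B]{BM} showed that one particular space, the orthoscheme complex, is not CAT(0) in types $D_4$, $F_4$ and $H_4$; see also Choi \cite{Ch}. Recently an Artin group on 116 generators was shown not to be CAT(0) \cite{O}. To our knowledge no example of finite type was known. We show that in most types the curvature condition in Bestvina's theorem cannot be raised to CAT(0), on any space.

\begin{main}
Let $\A$ be an Artin group of finite type.
\begin{itemize}
\item If $\A$ has an irreducible factor of type $D_n$ $(n\ge4)$, $E_6$, $E_7$, $E_8$, $F_4$ or $H_4$, then neither $\A$ nor $\G$ is CAT(0) {\rm(Theorem \ref{four} and Corollary \ref{all})}.
\item If all irreducible factors have at most six generators, then $\A$ is CAT(0) if and only if it has no such factor {\rm(Corollary \ref{all})}.
\item If $\A$ is a braid group on at least four strands, then in any geometric action of $\G$ on a CAT(0) space the translation lengths of the standard generators and twists are determined up to a common scale {\rm(Proposition \ref{oneclass})}.
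\item The mapping class groups of the spheres with $n\ge5$ punctures and of the closed surface of genus two are not CAT(0). The class of CAT(0) groups is not closed under finite extensions {\rm(Corollary \ref{mcg})}.
\end{itemize}
\end{main}

The proof takes place in the Tits boundary. Translation lengths satisfy linear relations that come from centralizers. This is the obstruction used by Kapovich--Leeb \cite{KL} and Bridson \cite{Bri} for mapping class groups of genus at least three, but here the relations have solutions. We add the inequalities which say that certain pentagons at infinity have length at least $2\pi$. Together they leave almost no freedom. (For rigidity results about low-dimensional actions of the four-strand braid group, see Crisp--Paoluzzi \cite{CP}.) We then exhibit a loop of length less than $2\pi$, modelled on the short spindles of \cite{BM}. A theorem of Bestvina--Kleiner--Sageev \cite{BKS} on quasiflats shows that the loop cannot be shortcut at one of its corners, and this gives the contradiction.

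The classification is not complete, and we leave two questions open.

\medskip\noindent{\bf Question 1}\quad Are the braid groups on eight or more strands CAT(0)?

\medskip\noindent{\bf Question 2}\quad Does the Artin group of type $D_4$ have a CAT(0) subgroup of finite index?

\medskip\noindent A positive answer to Question 1 is conjectured in \cite{BM}; see \cite{PV} for its current status. It would show that the list in the Main Theorem is complete.

\subsection{Artin groups}

Let $S$ be the standard generating set of $\A$, $m_{rt}$ the labels, $\W$ the Coxeter group and $\len\colon\A\to\Z$ the length homomorphism. We write $g^h=h^{-1}gh$. For $T\subset S$ let $\A_T=\<T\>$, let $\Delta_T$ be its Garside element, and put $z_T=\Delta_T^2$ and $z=z_S$. We also write $z_P$ for $z_T$ when $P=\A_T$. We use the following facts.
\begin{itemize}
\item The cohomological dimension of $\A$ is $|S|$ \cite{D,B}.
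\item In types $B_3$, $D_4$, $H_3$, $F_4$, $H_4$, the product of the generators in any order, raised to the power $3$, $3$, $5$, $6$, $15$ respectively, is the central element $\Delta$ \cite{BS}.
\item If $S$ and $T=S\setminus\{r\}$ are connected, the centralizer of $z_T$ contains $\A_T\times\<z\>$ with finite index. This is the corank one case of the description of centralizers by ribbons \cite{P,G}.
\item Winding numbers about the complexified walls give a homomorphism from the pure Artin group to the free abelian group on the reflections of $\W$. The \emph{winding vector} of $z_T^g$ is the sum of the reflections in the image of $\A_T^g$.
\end{itemize}

\subsection{CAT(0) spaces}

Suppose $\Gamma$ acts geometrically on a CAT(0) space $Y$. An abelian subgroup $Z$ is finitely generated, say of rank $k$, and
\begin{equation}\label{min}
\Min(Z)=\R^k\times Y_Z .
\end{equation}
The centralizer $C(Z)$ acts by translations on $\R^k$, and $C(Z)/Z$ acts geometrically on $Y_Z$; see \cite[II.6, II.7]{BH} and \cite{R}. In particular, if $\A$ is CAT(0) then so is $\G$. The converse holds because $\A$ has finite index in $\G\times\Z$.

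We give $\partial Y$ the angular metric $\angle$ \cite[II.9]{BH}. It is CAT(1), boundaries of closed convex subsets embed isometrically, and the boundary of a product is a spherical join. A local geodesic of length at most $\pi$ is a geodesic. Hence the endpoints of a local geodesic of length $l\in[\pi,2\pi]$ are at distance at least $2\pi-l$, and a closed local geodesic has length at least $2\pi$.

\section{Translation lengths}

From now on $\A$ is irreducible and $\G$ acts geometrically on a CAT(0) space $Y$. We regard this as an action of $\A$. By length considerations, elements of $\A$ that commute in $\G$ commute in $\A$.

\subsection{The inner product}

Let $|g|$ be the translation length of $g$. It is positive unless a nonzero power of $g$ lies in $\<z\>$, and then $g^+$ and $g^-$ denote the endpoints of an axis. For commuting $g,h$ put
$$\<g,h\>=\tfrac12\left(|gh|^2-|g|^2-|h|^2\right).$$
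This is invariant under conjugation, and $\<g,\cdot\>$ is a homomorphism on $C(g)$ by \eqref{min}. If $|g|,|h|>0$, then $\<g,h\>=|g||h|\cos\angle(g^+,h^+)$. We abbreviate this angle to $\angle(g,h)$.

\begin{lemma}\label{corank}
Let $T=S\setminus\{r\}$ be connected and $P=\A_T$. Then $P/\<z_P\>$ acts geometrically on a CAT(0) space $Y_P$, and $\partial Y$ contains the suspension of $\partial Y_P$ with poles $z_P^\pm$. The inner product of $Y_P$ is
$$\<g,h\>_P=\<g,h\>-\chi(g)\chi(h),\qquad\text{where }\chi(g)=\<g,z_P\>/|z_P| .$$
\end{lemma}

\begin{proof}
Apply \eqref{min} to $z_P$, whose centralizer in $\G$ contains $P$ with finite index.
\end{proof}

\subsection{A linear relation}

\begin{lemma}\label{lantern}
For $r\in T\subset S$ we have
$$\<r,z_T\>=2|r|^2+\sum_i\left(\<r_i,z_{T_i}\>-2|r|^2\right).$$
There is one term for each rank two parabolic subgroup of $\W_T$ containing $r$. The pair $T_i\subset T$ has the same label as that subgroup, and $r_i\in T_i$ is conjugate to $r$.
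\end{lemma}

\begin{proof}
Work in the reflection representation of $\W_T$, with fundamental chamber $C$. In the wall of $r$, take a generic segment from the face of $C$ to the face of $-C$. It crosses faces of codimension two, say $k$ of them, one for each parabolic subgroup in the statement. Push it slightly to the side of $C$. We obtain a gallery $\nu_1\cdots\nu_k$, where $\nu_i$ goes around the $i$th face. So
$$r_i\nu_i=\Delta_{T_i}=\nu_ir_{i+1}$$
for suitable $T_i$ and $r_i,r_{i+1}\in T_i$, with $r_1=r$. The gallery crosses every wall except that of $r$ exactly once. Hence $\Delta_T=\nu_1\cdots\nu_kr_{k+1}=r\nu_1\cdots\nu_k$.

Let $*$ denote reversal of words; it fixes Garside elements. Then $\nu_i\nu_i^*=z_{T_i}r_i^{-2}$. Put $e_i=\nu_i\cdots\nu_k\nu_k^*\cdots\nu_i^*$ and $e_{k+1}=1$. We have $z_T=re_1r$ and $e_i=(\nu_ie_{i+1}\nu_i^{-1})(\nu_i\nu_i^*)$. By downward induction $e_i$ commutes with $r_i$, and
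$$\<r_i,e_i\>=\<r_{i+1},e_{i+1}\>+\<r_i,z_{T_i}\>-2|r|^2 .$$
Now sum over $i$.
\end{proof}

The numbers of terms with label $m$ can be read off from the root systems. In type $B_3$ we call a generator \emph{long} if it belongs to the edge labelled 3, and \emph{short} otherwise.
$$\begin{array}{c|ccccccc}
 & A_n & B_3\text{ long} & B_3\text{ short} & H_3 & D_4 & F_4 & H_4\\ \hline
m=2 & \binom{n-1}{2} &1&2&2&3&6&15\\
m=3 & n-1 &2&0&2&4&4&10\\
m=4 & 0&1&2&0&0&3&0\\
m=5 & 0&0&0&2&0&0&6
\end{array}$$

\subsection{Local geodesics at infinity}

\begin{lemma}\label{ends}
Let $n=|S|$. Let $Z$ be generated by $n-1$ commuting pure elements, one of which is $z$, and let $g,h\in C(Z)$ be pure. Suppose the winding vectors of these $n+1$ elements are linearly independent. Then the four endpoints of $g$ and $h$ in $\partial Y_Z$ are at mutual distance $\pi$.
\end{lemma}

\begin{proof}
Winding numbers give a homomorphism from the pure part of $C(Z)$ to $\Z^{n-1}$ that is injective on $Z$. If $H$ is its kernel, then $Z\times H$ has finite index in $C(Z)$. So $H$ acts geometrically on $Y_Z$, and $n-1+\operatorname{cd}H\le n$. By \cite{St}, $H$ is free. Thus $Y_Z$ is Gromov hyperbolic, and distinct points of its boundary are at distance $\pi$. The images of $g$ and $h$ in $C(Z)/Z$ have infinite order and no common nontrivial power, so their endpoints are distinct.
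\end{proof}

Suppose $|S|=3$. A \emph{vertex} is a conjugate of $z_T$ with $T$ connected and $|T|\in\{1,2\}$. Two vertices are \emph{adjacent} if they are simultaneously conjugate to $z_T$ and $z_{T'}$, where one of $T,T'$ properly contains the other or they are distinct commuting generators. A path of vertices $g_0,g_1,\dots$ is \emph{reduced} if $g_{i-1}$ and $g_{i+1}$ always have different winding vectors. When listing vertices we write $r$ for $r^2$.

\begin{cor}\label{cycles}
For a reduced path and any choice of signs, the arcs $[g_{i-1}^\pm,g_i^\pm]$ form a local geodesic in $\partial Y$. For a reduced cycle their total length is at least $2\pi$.
\end{cor}

\begin{proof}
The winding vectors of $g_{i-1},g_i,g_{i+1},z$ are independent. Indeed, an irreducible rank two parabolic subgroup has at least three reflections, and each reflection lies in at least three rank two parabolic subgroups. Apply Lemma \ref{ends} with $Z$ generated by $g_i$ and $z$. It says that the two arcs meet at angle $\pi$ in $\partial\Min(g_i)$.
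\end{proof}

Changing the sign of a vertex replaces the two adjacent arcs by their supplements. So in a reduced cycle we may replace any even number of the lengths by their supplements, and the sum is still at least $2\pi$.

\section{Three generators}

Let $S=\{a,b,c\}$, with $a$ and $c$ commuting and $(m_{ab},m_{bc})$ equal to $(3,3)$, $(3,4)$ or $(5,3)$. These are the types $A_3$, $B_3$ and $H_3$. The \emph{standard pentagon} is the reduced cycle $a,z_{ab},b,z_{bc},c$.

\begin{definition}
Let $\pi/3\le\psi<\pi/2$, with $\psi=\pi/3$ unless the type is $B_3$. We call $Y$ \emph{$\psi$--standard} if one can choose an endpoint $\hat g\in\{g^+,g^-\}$ for each vertex $g$, equivariantly, so that
$$\angle(\hat a,\hat c)=\pi-\psi,\qquad
\angle(\hat a,\hat z_{ab})=\angle(\hat b,\hat z_{ab})=\angle(\hat c,\hat z_{bc})=\psi,\qquad
\angle(\hat b,\hat z_{bc})=\pi-2\psi .$$
\end{definition}

\subsection{Types $A_3$ and $H_3$}

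Suppose all generators are conjugate. For connected $T$ and $r\in T$ put $\lambda_T=\<r,z_T\>/\len z_T$, and let $\lambda_1=|r|^2$. Then $|z_T|^2=\lambda_T(\len z_T)^2$. So for $T\ne S$ the angle $\angle(r,z_T)$ is acute, and its squared cosine is $\lambda_T/\lambda_1$. Let $\mu=\<a,c\>$.

\begin{prop}\label{A3}
In type $A_3$ we have $2\lambda_{bc}=\lambda_1+\mu$. In type $A_3$, and in type $H_3$ whenever this relation holds, $Y$ is $\pi/3$--standard with all signs positive.
\end{prop}

\begin{proof}
Put $\theta=\angle(b,z_{bc})$, $\theta'=\angle(b,z_{ab})$ and $\phi=\angle(a,c)$. The standard pentagon, with all signs positive and then with one of $a,c$ reversed, gives
$$2\theta+2\theta'+\phi\ge2\pi,\qquad \phi\le2\theta,\qquad \phi\le 2\theta' .$$

In type $A_3$ we have $\theta=\theta'$. Put $t=\cos^2\theta$. Lemma \ref{lantern} with $\<r,z\>=0$ gives $\cos\phi=1-6t$. The first inequality gives $1-6t\le\cos4\theta=1-8t+8t^2$, so $t\ge1/4$. The second gives $1-6t\ge2t-1$, so $t\le1/4$. Thus $\theta=\pi/3$ and $\phi=2\pi/3$, and the relation follows.

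In type $H_3$ the relation says $\phi=2\theta$, and Lemma \ref{lantern} becomes $\cos^2\theta+\cos^2\theta'=1/2$. From $\theta\le\theta'$ we get $\cos\theta'\le1/2$. From $\theta'\ge\pi-2\theta$ we get $\cos\theta'\le1-2\cos^2\theta=2\cos^2\theta'$, so $\cos\theta'\ge1/2$. Hence $\theta=\theta'=\pi/3$.
\end{proof}

\subsection{Type $B_3$}

Here $a$ and $b$ are conjugate, and $\Delta_{bc}$ commutes with $b$ and $c$. Put
$$L=|a|^2,\quad M=|c|^2,\quad \mu=\<a,c\>,\quad k=\<a,z_{ab}\>,\quad e=\<b,\Delta_{bc}\>,\quad f=\<c,\Delta_{bc}\> .$$

\begin{prop}\label{B3}
The vector $(L,M,\mu,k,e,f)$ has one of the following forms.
\begin{itemize}
\item[\rm(i)] $\big(2\alpha^2,\ 2\beta^2,\ -\alpha\beta,\ 3\alpha^2,\ \alpha(\alpha+\beta),\ \beta(\alpha+\beta)\big)$, with $\alpha\beta(\alpha+\beta)\ne0$.
\item[\rm(ii)] $L\,(1,\ 4x^2,\ -2x^2,\ 6x^2,\ 2-4x^2,\ 4x^2)$, with $0<x<1/2$.
\item[\rm(iii)] $L\,(1,\ 4,\ 2-4x^2,\ 6x^2,\ -2x^2,\ 4x^2)$, with $0<x<1/2$.
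\end{itemize}
In case {\rm(i)}, $Y$ is $\pi/3$--standard, where $a,c,z_{ab},z_{bc}$ have the signs of $\alpha,\beta,\alpha,\alpha+\beta$. In case {\rm(ii)}, $Y$ is $\psi$--standard with $\cos\psi=x$ and all signs positive. In all cases $k\le3L/2$.
\end{prop}

\begin{proof}
Choose $\epsilon=\pm1$ with $\epsilon f\ge0$. Write the angles $\angle(c^\epsilon,z_{bc})$, $\angle(a,c^\epsilon)$, $\angle(b,z_{bc})$, $\angle(a,z_{ab})$ as $\frac\pi2-A$, $\frac\pi2-B$, $\frac\pi2-C$, $\frac\pi2-\Psi$. Then $A\ge0$ and $\Psi>0$. Put $x=\sin A$.

We use three reduced cycles. The standard pentagon gives
$$|B+C|\le\tfrac\pi2-2\Psi-A,\qquad |B-C|\le\tfrac\pi2-2\Psi+A .$$
Since $b^{ab}=a$ and $c^{ab}=c^b$, there is a second pentagon $a,\ c,\ z_{bc},\ c^b,\ z_{bc}^{ab}$. It gives
$$|B+C|\le\tfrac\pi2-3A,\qquad |B-C|\le\tfrac\pi2-A .$$
Finally, $\rho=abc$ satisfies $\rho a\rho^{-1}=b$ and has central cube. So the conjugates of $a$ and $z_{ab}$ by powers of $\rho$ form a hexagon. It is reduced because $c$ does not normalize $\W_{ab}$, and it gives $\Psi\le\pi/6$. With $\Theta=\max(A,\Psi)$ we conclude
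\begin{equation}\label{ineq}
\Theta\le\tfrac\pi6,\qquad |B+C|\le\tfrac\pi2-2\Theta-A,\qquad |B-C|\le\tfrac\pi2-2\Theta+A .
\end{equation}

Lemma \ref{lantern} gives $M=2f+2\mu$ and $2L=k+e+\mu$. Also $|\Delta_{bc}|^2=2e+2f$ and $k=6L\sin^2\Psi$. In terms of the nonzero numbers $l_1=\epsilon|c|$, $l_2=|\Delta_{bc}|$ and $l_3=2|a|$, these relations read
\begin{equation}\label{lin}
l_1=2xl_2+l_3\sin B,\qquad l_2=2xl_1+l_3\sin C,\qquad (1-3\sin^2\Psi)\,l_3=l_1\sin B+l_2\sin C .
\end{equation}

{\bf Case 1}\quad $A=\pi/6$.

By \eqref{ineq}, $C=-B$ and $|B|\le\pi/6$. By \eqref{lin}, $l_1-l_2=l_3\sin B$ and $3\sin^2\Psi+\sin^2B=1$. Hence $\Psi=|B|=\pi/6$. This is (i), with $\sqrt2\,\alpha=-l_3\sin B$ and $\sqrt2\,\beta=l_1$.

{\bf Case 2}\quad $A<\pi/6$.

The determinant of the system \eqref{lin} vanishes. This is the first equality below, where $h=\sin^2\Theta$:
\begin{align*}
3(1-4x^2)\sin^2\Psi&=\big(\cos(B+C)-2x\big)\big(\cos(B-C)+2x\big)\\
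&\ge\big(\sin(2\Theta+A)-2x\big)\big(\sin(2\Theta-A)+2x\big)\\
&=3(1-4x^2)h+(1-4h)(h-x^2).
\end{align*}
The inequality follows from \eqref{ineq}. Both factors on its right are nonnegative, since $\sin(2\Theta+A)\ge\sin3A\ge2x$. But $h\ge\sin^2\Psi>0$ and $x^2\le h\le1/4$, so equality holds throughout. Thus $\Theta=\Psi$, this angle is $A$ or $\pi/6$, and the last two bounds in \eqref{ineq} are attained. Therefore
$$(B,C)=\pm\big(-A,\ \tfrac\pi2-2\Psi\big)\quad\text{or}\quad(B,C)=\pm\big(\tfrac\pi2-2\Psi,\ -A\big).$$
If $\Psi=\pi/6$, the first two equations of \eqref{lin} give $l_1=0$ or $l_2=0$, which is impossible. If $\Psi=A$, they give $(l_1,l_2)=\pm(x,1)\,l_3$ or $(l_1,l_2)=\pm(1,x)\,l_3$. The sign is $+$ because $l_2>0$. These are (ii) and (iii).

The remaining assertions follow by computing cosines.
\end{proof}

\section{Branching at infinity}

We keep the notation of the previous section and put $\gamma=acb$. Let $\ell$ be the subgroup generated by $a$ and $c$, and let $E\subset Y$ be an $\ell$--invariant flat.

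\begin{thm}\label{branch}
The set $\partial E\setminus\{a^\pm,c^\pm\}$ is open in $\partial Y$ for the angular metric.
\end{thm}

We will compare $Y$ with Brady's complex $K$ \cite{Br}, which is the normal form complex \cite{CMW} of the dual Garside structure \cite{Be} with Garside element $\gamma$. Its vertices are the cosets of the cyclic group generated by $\gamma$. The link of a vertex is the incidence graph of the simple elements of ranks one and two. With equilateral triangles, $K$ is a CAT(0) 2--complex, and $\G$ acts on it geometrically.

The only simple elements of rank one below $ac$ are $a$ and $c$. So for $g\in\ell$ the edge $[g,gac]$ lies in exactly two triangles. They form a rhombus with vertices $g,ga,gac,gc$, \emph{whose interior is open in $K$}. These rhombi tile a flat $E_K$, whose link at the base vertex is the embedded hexagon $a,ac,c,cb,b,ab$.

We also need the following result \cite[Theorems 1.1 and 4.1]{BKS}. \emph{In a proper, cocompact, piecewise Euclidean CAT(0) 2--complex, each 2--quasiflat is at finite Hausdorff distance from a closed set that is locally isometric to $\R^2$ outside a ball.}

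\begin{proof}[Proof of Theorem \ref{branch}]
Suppose not. Then there is $\omega\in\partial Y$ whose nearest point $\zeta$ on $\partial E$ is none of $a^\pm,c^\pm$, and such that $\theta=\angle(\omega,\zeta)\in(0,\pi/2)$.

{\bf Step 1}\quad We attach a half-plane to $E$.

View $E$ as a vector space and $\zeta$ as a unit vector. For $\eta\in\partial Y$ with Busemann function $b_\eta$, consider the convex function
$$F_\eta(x)=b_\eta(x)+(x\cdot\zeta)\cos\theta\qquad(x\in E).$$
Recall that $b_\eta$ has asymptotic slope $-\cos\angle(\eta,\eta')$ along rays to $\eta'$. So the function $x\mapsto\lim_{t\to\infty} F_\omega(tx)/t$ is convex, vanishes at $\zeta$, and is at least $(x\cdot\zeta-|x|)\cos\theta$. This lower bound vanishes to second order at $\zeta$, so the function is nonnegative.

Hence $F_\omega(x)+\varepsilon|x|$ has a minimum point $x_\varepsilon$ for each $\varepsilon>0$, and $F_\omega(x)\ge F_\omega(x_\varepsilon)-\varepsilon|x-x_\varepsilon|$ on $E$. Move $x_\varepsilon$ into a fixed compact set by an element of $\ell$, and pass to a limit of the translates of $\omega$ in the cone topology as $\varepsilon\to0$. We obtain $\omega_1$ such that $F_{\omega_1}$ attains its minimum. By lower semicontinuity, $\angle(\omega_1,\zeta)\le\theta$.

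On the ray from a minimum point to $\zeta$, the function $F_{\omega_1}$ has asymptotic slope at most $0$, so it is constant. Translate points far out on this ray back by $\ell$ and pass to a limit again. We obtain $\omega_2$ such that $F_{\omega_2}$ is minimal on a whole line $\Lambda\subset E$ in the direction $\zeta$.

The slopes of $b_{\omega_2}$ along $\Lambda$ show that $\angle(\omega_2,\zeta)=\theta$ and $\angle(\omega_2,-\zeta)=\pi-\theta$. These add up to $\pi$, so they equal the corresponding angles at each point of $\Lambda$. By the flat sector theorem \cite[II.9.9]{BH}, the rays from $\Lambda$ to $\omega_2$ sweep out a flat half-plane $H$.

The function $b_{\omega_2}-b_\zeta\cos\theta$ is 2--Lipschitz, and on $E$ it is $F_{\omega_2}$ up to a constant. Its value at $y\in H$ is less than its minimum on $E$ by $d(y,\Lambda)\sin\theta$. Therefore
$$d(y,E)\ge\tfrac12\,d(y,\Lambda)\sin\theta\qquad(y\in H).$$
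Let $E^+$ and $E^-$ be the halves of $E$ bounded by $\Lambda$. It follows that $E^+\cup H$ is a bi-Lipschitz plane, and that points of $E$ far from $\Lambda$ are far from $H$.

{\bf Step 2}\quad We transfer this plane to $K$.

Let $\Phi\colon Y\to K$ be a coarsely equivariant quasi-isometry. On $E$ it is at bounded distance from an $\ell$--equivariant affine map $E\to E_K$. Let $\Lambda_K$ and $E_K^\pm$ be the images of $\Lambda$ and $E^\pm$ under that map. By the choice of $\zeta$, the line $\Lambda_K$ is parallel to no side of the rhombi. Let $\Sigma$ be the closed set that \cite{BKS} associates to the quasiflat $\Phi(E^+\cup H)$.

We claim that $\Sigma$ contains every $x\in E_K^+$ far enough from $\Lambda_K$. Fix $R>0$ so that $\Sigma$ is within Hausdorff distance $R$ of $E_K^+\cup\Phi(H)$, and choose $y\in\Sigma$ within $R$ of $x$. If $x$ is far from $\Lambda_K$, then $\Sigma$ contains a flat disc $D$ of radius $4R$ about $y$. This disc is far from $\Phi(H)$, so it lies within $R$ of $E_K$.

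Suppose a point $y'\in D$ with $d(y,y')\le2R$ is not in $E_K$. In the link of $y'$, which is a graph of girth at least $2\pi$, the circle of directions of $D$ contains a point at distance at least $\pi$ from any given point. So the shortest segment from $E_K$ to $y'$ can be prolonged by a length $2R$ inside $D$. It then ends more than $2R$ from $E_K$, a contradiction. Thus the disc of radius $2R$ about $y$ in $D$ lies in $E_K$. It is therefore the disc of that radius in $E_K$, and it contains $x$. This proves the claim.

{\bf Step 3}\quad We show that $\Sigma$ spreads across $\Lambda_K$.

Outside a ball $\Sigma$ is a locally convex surface. If it contains two adjacent sides of a rhombus there, it contains a neighborhood of the corner in the rhombus. Its intersection with the open rhombus is closed, and is open by invariance of domain. So $\Sigma$ contains the whole rhombus.

Choose coordinates $(t_1,t_2)$ on $E_K$ in which the rhombi are unit squares, $\Lambda_K$ has positive slope, and $E_K^+$ lies to its right. Choose an integer $n_2$ so that $\{t_2\ge n_2\}$ misses the ball. By Step 2, $\Sigma$ contains a horizontal ray $\{t_1\ge n_1,\ t_2=n_2\}$, and in every row it contains all squares far enough to the right. Filling in each row from right to left, and the rows from bottom to top, we find that $\Sigma$ contains the quadrant $\{t_1\ge n_1,\ t_2\ge n_2\}$. This quadrant contains points of $E_K^-$ arbitrarily far from $\Lambda_K$. Such points are far from $E_K^+\cup\Phi(H)$, a contradiction.
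\end{proof}

\begin{cor}\label{turn}
Let $Y$ be $\psi$--standard, and let $\xi\in\partial E$ be at distance less than $\pi/2$ from both $\hat a$ and $\hat c$. Then $\angle(\xi,\gamma^{-1}\xi)=\pi$.
\end{cor}

\begin{proof}
Let $I$ be the open arc between $\hat a$ and $\hat c$. Its length $\pi-\psi$ is obtuse, so $\xi\in I$, and $\xi$ is more than $\pi/2-\psi$ from each end. The ends of $I'=\gamma^{-1}I$ belong to $a^\gamma=a^b$ and $c^\gamma=c^b$.

By Corollary \ref{cycles}, the paths $a,z_{ab},a^b$ and $c,z_{bc},c^b$ give geodesics. So corresponding ends of $I$ and $I'$ are at distance $2\psi$. If $m_{ab}=3$, then
$$(a,c^b)=(b,c)^{ab},\qquad (a^b,c)=(b,c)^{a^{-1}} .$$
If $m_{bc}=3$, then similarly $(a,c^b)=(a,b)^{c^{-1}}$ and $(a^b,c)=(a,b)^{cb}$. Either way, Corollary \ref{cycles} shows that non-corresponding ends are at distance $\pi-\psi$.

In particular no end of $I'$ lies in the closure of $I$. Both arcs are open in $\partial Y$ by Theorem \ref{branch} and have the same length, so they are disjoint. A path from $\xi$ to $\gamma^{-1}\xi$ must therefore leave $I$ and enter $I'$ through ends. If these ends correspond, its length exceeds $2(\pi/2-\psi)+2\psi=\pi$. If not, its length is at least $2(\pi-\psi)>\pi$. Points at distance less than $\pi$ are joined by a geodesic, so the corollary follows.
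\end{proof}

\section{Four generators}

\subsection{One conjugacy class of generators}

\begin{prop}\label{oneclass}
Let $\A$ be of type $A_n$ $(n\ge3)$, $D_4$ or $H_4$. There is $\kappa>0$ such that
$$\lambda_T=\kappa\left(\frac1{|T|}-\frac1{|S|}\right),\qquad \<r,t\>=-\frac{\kappa}{|S|}$$
for all connected $T$ and all distinct commuting generators $r,t$.
\end{prop}

\begin{proof}
Passing to a parabolic subgroup by Lemma \ref{corank} subtracts a constant from all the numbers $\lambda_T$ and $\<r,t\>$. The relation of Proposition \ref{A3} is unaffected by this, so it holds in $Y$ for every standard subgroup of type $A_3$.

The edges labelled 3 are all conjugate, and each commuting pair is conjugate to one in such a subgroup. Hence $\mu=\<r,t\>$ is the same for all commuting pairs. With $\kappa=\lambda_1-\mu>0$, we have $\lambda_T=\mu+\kappa/2$ for every edge $T$ labelled 3. In type $H_4$, Proposition \ref{A3} applied to $H_3$ gives the same value for the edge labelled 5.

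A term with label $m$ in Lemma \ref{lantern} now equals $2(m-1)\mu+(m-2)\kappa$. If $\W_T$ has $N$ reflections, then $1+\sum(m-1)=N$, and the table gives $2+\sum(m-2)=2N/|T|$. Since $\len z_T=2N$, we get $\lambda_T=\mu+\kappa/|T|$. Finally $\lambda_S=0$.
\end{proof}

\subsection{The angles}

Let $S=\{a,b,c,d\}$. In type $D_4$ the central node is $b$. In types $F_4$ and $H_4$ the diagram is the path $a,b,c,d$, with labels $3,4,3$ and $5,3,3$ respectively. Put $P=\A_{abc}$, keep $\ell=\A_{ac}$ and $\gamma=acb$, and define
$$\begin{array}{c|ccc}
 & D_4&F_4&H_4\\ \hline
P'&P&\A_{bcd}&P\\
Q&\A_{ac}&\A_{cd}&\A_{ab}
\end{array}$$
The inclusions of $P$ and $P'$ in $\A$ are isomorphisms on abelianizations. So for $p=z_P^{\pm1}$ and $p'=z_{P'}^{\pm1}$, the maps $\<\cdot,p\>/|p|$ and $\<\cdot,p'\>/|p'|$ extend to homomorphisms $\chi,\chi'\colon\A\to\R$.

\begin{prop}\label{angles}
After applying the symmetry of the diagram in type $F_4$ if necessary, one can choose $u=a^{\pm1}$, $v=c^{\pm1}$, $q=z_Q^{\pm1}$ and the signs in $p,p'$ so that the following holds. The space $Y_P$ is $\psi$--standard for some $\psi$, with $\hat a=u^+$ and $\hat c=v^+$. There are $0<\sigma<\pi/4$ and $0<\sigma'<\pi/2$, with sines $s$ and $s'$, such that
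$$-\frac{\<u,v\>}{|u||v|}=\frac{\chi(u)}{|u|}=\frac{\chi'(v)}{|v|}=ss',\qquad
\frac{\chi'(u)}{|u|}=\cos2\sigma,\qquad
\frac{\chi(v)}{|v|}=\cos2\sigma',\qquad
\frac{\chi'(q)}{|q|}=s .$$
\end{prop}

\begin{proof}
In types $D_4$ and $H_4$, Propositions \ref{A3} and \ref{oneclass} give this with all signs positive and $s=s'=1/\sqrt3$.

In type $F_4$, define $L,M,\mu,k,e,f$ as in Proposition \ref{B3}, but measured in $Y$, and let $k'=\<c,z_{cd}\>$. The three commuting pairs of generators are conjugate. The quantities
$$J_1=6L-k,\qquad J_2=2L+2\mu-e,\qquad J_3=2M+2\mu-f,\qquad J_4=6M-k'$$
do not change when we subtract $\chi\otimes\chi$ or $\chi'\otimes\chi'$ from the inner product. So $J_1,J_2,J_3$ can be computed in $Y_P$, and $J_4,J_3,J_2$ play the same roles in $Y_{P'}$. In case (i) of Proposition \ref{B3},
\begin{equation}\label{J}
J_1=9\alpha^2,\qquad J_2=3\alpha(\alpha-\beta),\qquad J_3=3\beta(\beta-\alpha).
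\end{equation}
In case (iii), \eqref{J} holds for some $\alpha\neq0$ and $\beta=-2\alpha$. In case (ii), $J_2=J_3=0$ and $J_1>0$. Lemma \ref{lantern}, for $T=S$ and for $T=\{b,c,d\}$, gives
\begin{gather}
12(L+\mu)=2J_1+3J_2,\qquad 12(M+\mu)=2J_4+3J_3,\label{F1}\\
\<b,z_{P'}\>=4e+4\mu-2L,\qquad \<c,z_{P'}\>=2k'+2f+2\mu-4M .\label{F2}
\end{gather}
Also $|z_{P'}|^2=6\<b,z_{P'}\>+12\<c,z_{P'}\>$.

{\bf Case 1}\quad $(J_2,J_3)\ne(0,0)$.

Each of $Y_P$ and $Y_{P'}$ is in case (i) or (iii). The numbers $J_2,J_3$ determine $(\alpha,\beta)$ up to sign, so \eqref{J} for $Y_{P'}$ gives $J_4=9\beta^2$. We cannot have both $\beta=-2\alpha$ and $\alpha=-2\beta$. By symmetry we may therefore assume that $Y_P$ is in case (i).

Let $x=\chi(a)$ and $y=\chi(c)$. Lemma \ref{corank} gives $L+\mu=2\alpha^2-\alpha\beta+x(x+y)$ and $M+\mu=2\beta^2-\alpha\beta+y(x+y)$. Comparing with \eqref{F1},
$$x(x+y)=\tfrac14\alpha(\alpha+\beta),\qquad y(x+y)=\tfrac14\beta(\alpha+\beta).$$
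Since $\alpha+\beta\ne0$, we have $(x,y)=(\alpha,\beta)/2$ for a suitable sign in $p$. Hence
$$L=\tfrac94\alpha^2,\quad M=\tfrac94\beta^2,\quad\mu=-\tfrac34\alpha\beta,\quad k'=\tfrac92\beta^2,\quad e=\tfrac32\alpha(\alpha+\beta),\quad f=\tfrac32\beta(\alpha+\beta).$$
By \eqref{F2}, $z_{P'}$ has inner products $\frac32\alpha(\alpha+2\beta)$ and $\frac32\beta(\alpha+2\beta)$ with $b$ and $c$. So $\chi'=\chi$ for a suitable sign in $p'$. Give $u$ the sign of $\alpha$, and give $v$ and $q$ the sign of $\beta$. Since $|q|^2=6k'$, the assertions hold with $s=s'=1/\sqrt3$.

{\bf Case 2}\quad $J_2=J_3=0$.

Now $Y_P$ is in case (ii), or in case (i) with $\alpha=\beta$. So it is $\psi$--standard with all signs positive, and we take all the other signs positive too. Put $w=-\mu$. By \eqref{F1}, $k=k'=6w$, so $w>0$. Also $J_1=6(L-w)$ and $J_4=6(M-w)$ are positive. Define $\sigma,\sigma'\in(0,\pi/2)$ by $s^2=w/L$ and $s'^2=w/M$. By symmetry we may assume $s\le s'$.

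Equations \eqref{F2} give $\chi'(b)=(L-2w)/\sqrt L$ and $\chi'(c)=w/\sqrt L$. Symmetrically, $\chi(c)=(M-2w)/\sqrt M$ and $\chi(a)=w/\sqrt M$. With $|q|^2=36w$, these are the required formulas. The last assertion of Proposition \ref{B3}, applied to $Y_{P'}$, gives
$$\frac14\ge\frac{k'/6-\chi'(c)^2}{M-\chi'(c)^2}=\frac{s'^2(1-s^2)}{1-s^2s'^2}\ge\frac{s^2}{1+s^2}.$$
Thus $s^2\le1/3$, and $\sigma<\pi/4$.
\end{proof}

\subsection{A triangle of parabolic subgroups}

\begin{lemma}\label{triangle}
There are an integer $j$ and conjugates $P_0,P_1$ of $P'$ such that
\begin{itemize}
\item $P_i$ contains $\ell_i=\ell^{\gamma^{j+i}}$ for $i=0,1$;
\item $P_0\cap P_1$ contains a conjugate of $Q$;
\item the images of $P_0$ and $P_1$ in $\W$ differ from that of $P$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Type $D_4$}\quad Let $\delta=d\gamma$. Then $P$ contains $\ell$ and $\ell^\delta=\ell^\gamma$, and $\delta^3$ is central. Take $j=0$, $P_0=P^{\delta^{-1}}$ and $P_1=P^\delta$. Both contain $\ell^{\delta^{-1}}=\ell^{\delta^2}$.

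In the other two types let $\delta=\gamma d$ and $\tau=d\gamma d=(ac)\,d\,(cb)$, so that $\delta^2=\gamma\tau$. Put $y_n=d^{\delta^n}$. The relation $cdc=dcd$ gives $d^\delta=c^b$ and $c^\tau=d$. That is,
$$y_1=c^\gamma,\qquad y_{-2}=c^{\gamma^{-1}} .$$

{\bf Type $F_4$}\quad Take $j=1$, $P_0=(P')^{\delta^2}$ and $P_1=(P')^{\delta^3}$. The group $\ell^\gamma$ is generated by $a^\delta$ and $d^\delta$. Conjugation by $\delta^{-2}$ takes these to $cbc^{-1}$ and $cdc^{-1}$, which lie in $P'$. So $\ell_0\subset P_0$.

The group $\ell^{\gamma^2}=\ell^{\gamma^{-1}}$ is generated by $a^{\delta^{-1}}$ and $y_{-2}$. Conjugation by $\delta^3$ takes these to $a^{\delta^2}=b^{cbd}$ and $y_1=c^b$, which lie in $P'$. Since $\delta^6$ is central, $\ell_1\subset P_1$.

Finally $(P')^{\delta^{-1}}=(P')^{a^{-1}}$ contains $Q$, so $Q^{\delta^3}\subset P_0\cap P_1$.

{\bf Type $H_4$}\quad The relations $bcb=cbc$ and $ababa=babab$ give
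$$c^{\gamma^2}=b^{ab},\qquad c^{\gamma^{-1}}=b^{a^{-1}},\qquad c^{\gamma^{-2}ac}=b^{a^{-1}b^{-1}}=a^{ba},\qquad a^{\gamma^{-1}ac}=a^{b^{-1}}=b^{aba}.$$
All four elements lie in $\A_{ab}$, so they commute with $d$. The first two identities then give $y_2=c^{\gamma^2}$ and $y_{-3}=c^{\gamma^{-2}}$. The last two give
$$(c^{\gamma^{-2}})^\tau=a^{bacb}=a^{\gamma^2},\qquad (a^{\gamma^{-1}})^\tau=b^{abacb}=c^{\gamma^3}.$$
Since $\gamma^5$ is central in $P$, it follows that
$$y_4=y_2^{\gamma\tau}=a^{\gamma^2},\qquad y_{-5}=y_{-3}^{\tau^{-1}\gamma^{-1}}=a^{\gamma^{-2}} .$$
So $\ell^{\gamma^2}$ is generated by $y_2,y_4$, and $\ell^{\gamma^3}$ by $y_{-5},y_{-3}$. Conjugation by $\delta^7$ takes the second group to the first. Take $j=2$, $P_0=P^{\delta^7}$ and $P_1=P^{\delta^{-7}}=P^{\delta^8}$. As $P^\delta=P^d$ contains $Q$, we have $Q^{\delta^7}\subset P_0\cap P_1$.

It remains to compare images in $\W$. In type $F_4$ the images of $P$ and $P'$ are not conjugate. In the other types the exponents of $\delta$ used are prime to its order modulo the center. So if the image of $P_i$ equalled that of $P$, then $\delta$, and hence $d$, would normalize $\W_{abc}$. This is false.
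\end{proof}

\begin{thm}\label{four}
In types $D_4$, $F_4$ and $H_4$, the group $\G$ does not act geometrically on a CAT(0) space.
\end{thm}

\begin{proof}
Suppose it acts on $Y$, and use the notation of Proposition \ref{angles} and Lemma \ref{triangle}. Let $p_i$ be the conjugate of $p'$ that belongs to $P_i$, and let $u_i,v_i\in\ell_i$ be the conjugates of $u,v$ by $\gamma^{j+i}$.

The images of $P$ and $P_i$ in $\W$ share only the two reflections of $\ell_i$. Together they do not contain all reflections, since each has $6$ out of $12$, $9$ out of $24$, or $15$ out of $60$. So Lemma \ref{ends} applies to $p$ and $p_i$, with $Z$ generated by $u_i^2,v_i^2,z$. It shows that $\partial Y$ contains a round 2--sphere whose equator is the boundary of a flat of $\ell_i$, with $p^+$ and $p_i^+$ in opposite open hemispheres. The closed hemisphere containing $p^+$ lies in $\partial\Min(p)$.

A point of a given hemisphere is determined by its distances from $u_i^+$ and $v_i^+$. By Proposition \ref{angles}, we may therefore identify the sphere with the unit sphere of $\R^3$ so that
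$$\begin{array}{ll}
u_i^+=(\cos\sigma,\,0,\,s),\qquad & v_i^+=(0,\,\cos\sigma',\,-s'),\\[2pt]
p_i^+=(\cos\sigma,\,0,\,-s), & p^+=(0,\,\cos\sigma',\,s').
\end{array}$$
Indeed the inner products are correct, and $p_i^+-u_i^+$ and $p^+-v_i^+$ point in opposite vertical directions. Thus
$$\angle(p^+,p_i^+)=\tfrac\pi2+\arcsin(ss').$$

The geodesic from $p^+$ to $p_i^+$ starts in the direction of the vector $p_i^++ss'p^+$. By Lemma \ref{corank}, this direction is a point $\xi_i$ on the circle of $\ell_i$ in $\partial Y_P$. The inner products of the vector with $u_i^+$ and $v_i^+$ are
$$\cos2\sigma+s^2s'^2>0\qquad\text{and}\qquad ss'(1+\cos2\sigma')>0 .$$
So in $\partial Y_P$ the point $\xi_i$ is at distance less than $\pi/2$ from the attracting endpoints of both $u_i$ and $v_i$. The coordinates do not depend on $i$, so $\xi_1=\gamma^{-1}\xi_0$. Corollary \ref{turn}, conjugated by $\gamma^j$, gives $\angle(\xi_0,\xi_1)=\pi$.

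Hence the path $p_0^+,p^+,p_1^+$ is a local geodesic of length $\pi+2\arcsin(ss')$, and
$$\angle(p_0^+,p_1^+)\ge\pi-2\arcsin(ss')>\pi-2\sigma .$$
On the other hand, a conjugate $q_0$ of $q$ lies in both $P_0$ and $P_1$. By Proposition \ref{angles}, $\angle(p_i^+,q_0^+)=\pi/2-\sigma$ for $i=0,1$. This contradicts the triangle inequality.
\end{proof}

\section{Applications}

\subsection{Artin groups of finite type}

\begin{cor}\label{all}
Let $\A$ be any Artin group of finite type. If it has a factor of type $D_n$ $(n\ge4)$, $E_6$, $E_7$, $E_8$, $F_4$ or $H_4$, then $\A$ and $\G$ are not CAT(0). If it has no such factor, and no factor of type $A_n$ or $B_n$ with $n\ge7$, then both are CAT(0).
\end{cor}

\begin{proof}
Recall that $\A$ is CAT(0) if and only if $\G$ is. Suppose $\A=\A_1\times\A_2$ is CAT(0), and let $Z$ be a maximal abelian subgroup of $\A_2$. Then $C(Z)/Z=\A_1$ is CAT(0) by \eqref{min}. So the property passes to irreducible factors. By Lemma \ref{corank}, it then passes down the chains $D_n\supset D_{n-1}\supset\cdots\supset D_4$ and $E_8\supset E_7\supset E_6\supset D_5$. Theorem \ref{four} gives the first assertion.

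The groups with at most three generators, and those of type $A_n$ with $n\le6$, are CAT(0) by \cite{Br,BM,HKS,J}. The group of type $B_n$ has finite index in the group of type $A_n$. Products of CAT(0) groups are CAT(0), and the second assertion follows.
\end{proof}

By \cite{HO}, the groups in the first assertion are Helly. So they are Garside groups that are Helly but not CAT(0). By \cite{Br}, four is the least number of generators of an Artin group of finite type that is not CAT(0).

\subsection{Mapping class groups and finite extensions}

Let $S_{0,n}$ be the sphere with $n$ punctures, and let $\Mod(S_{0,n})$ be its mapping class group, in which punctures may be permuted. See \cite{FM} for the standard facts used below.

\begin{cor}\label{mcg}
The groups $\Mod(S_{0,n})$ for $n\ge5$, and the mapping class group of the closed surface of genus two, are not CAT(0). However, $\Mod(S_{0,5})$ has a CAT(0) subgroup of index five.
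\end{cor}

\begin{proof}
The stabilizer of a puncture has index $n$ in $\Mod(S_{0,n})$. It is the group $\G$ of type $A_{n-2}$, which for $n=5$ acts geometrically on $K$.

Suppose $\Mod(S_{0,n})$ acts geometrically on a CAT(0) space. Let $r_1,\dots,r_{n-2}$ be the generators of $\G$, and let $T=\{r_1,\dots,r_{n-3}\}$. Each of $(r_1^2,r_3^2)$ and $(r_1^2,z_T)$ is a pair of Dehn twists about curves that bound disjoint twice-punctured discs. So the two pairs are conjugate in $\Mod(S_{0,n})$, and $\<r_1^2,r_3^2\>=\<r_1^2,z_T\>$. By Proposition \ref{oneclass}, the left side is negative and the right side is positive. This is a contradiction.

The genus two group is a central extension of $\Mod(S_{0,6})$ by $\Z/2$. If it were CAT(0), the quotient would be CAT(0) by \eqref{min}.
\end{proof}

\end{document}
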